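\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\op}{\mathrm{op}}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{pr}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{thm}[dfn]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}

\title{Local algebraicity of resolvents on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a self-adjoint matrix over the group algebra of a word-hyperbolic group, we prove that the kernel of the resolvent has a convergent Puiseux expansion at every real point. Hence the spectral distribution consists of finitely many atoms and a density which is real analytic apart from finitely many algebraic singularities. This is a counterpart, for all hyperbolic groups, of the algebraicity theorems for free groups and free semicircular elements. We also prove that kernel projections and square-summable rational operators over a hyperbolic group decay exponentially, and so lie in the reduced $C^*$-algebra.
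\end{abstract}
\maketitle

\section{Introduction}

A theorem of Kronecker recognizes the rational functions on the circle by the finite rank of their Hankel operators. A. Connes \cite{Co94} proposed such a criterion for free groups. It was established by G. Duchamp and C. Reutenauer \cite{DR97} in the reduced $C^*$-algebra and by P. A. Linnell \cite{Li00} for affiliated operators. A. Miyagawa \cite{Mi21} proved it for free semicircular elements, and S. Yin \cite{Yi26} for normal tuples with a dual system.

For free groups and free semicircular elements, the source of finiteness is that one edge disconnects a tree. This has two analytic consequences. First, a bounded rational operator has exponentially decaying coefficients, so it is a norm limit of polynomials \cite{DR97,Li00,Mi21}. Second, the Cauchy transform of a self-adjoint polynomial is an algebraic function; see K. Aomoto \cite{Ao84}, R. Sauer \cite{Sa03}, and D. Shlyakhtenko and P. Skoufranis \cite{SS15}. The second fact gives a complete qualitative description of spectral distributions.

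In this paper we prove the first fact, and a local form of the second, for every word-hyperbolic group $\Gamma$. Such a group may have one end and property (T). Let $\E$ be the algebra of functions $b$ on $\Gamma$ with $\sum_g e^{2t|g|}|b(g)|^2<\infty$ for some $t>0$, so that $\C\Gamma\subset\E\subset C^*_r(\Gamma)$. We identify a convolution operator with its kernel.

\begin{thm}[Theorem \ref{main}]
Let $a\in M_n(\E)$ be self-adjoint, for instance a self-adjoint matrix over $\C\Gamma$. For every $z_0\in\R$ and $\varepsilon>0$ there are an integer $q\ge1$ and functions $F_j:\Gamma\to M_n(\C)$ such that
$$(a-z)^{-1}=\sum_{j\ge -q}F_j\,(z-z_0)^{j/q}$$
for all $z$ near $z_0$ with $\Ima z>0$. The series converges in $\ell^2(\Gamma,e^{-\varepsilon|g|})$.
\end{thm}

The expansion holds at every real point, including band edges, embedded eigenvalues and points where the kernel blows up.

\begin{cor}[Corollary \ref{spectral}]
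The spectral distribution of $a$ is the sum of finitely many atoms and an absolutely continuous measure. The density is real analytic outside a finite set, and has a convergent Puiseux expansion on each side of every point. The spectrum is a finite union of intervals and points.
\end{cor}

In particular, the Novikov--Shubin invariant of a matrix over $\C\Gamma$ is positive and rational unless there is a spectral gap. This is what J. Lott and W. L\"uck \cite{LL95} conjectured; for general groups even positivity fails \cite{Gr15}. Our second theorem is the algebraic basis of the first.

\begin{thm}[Theorem \ref{division} and Corollary \ref{rational}]
The kernel projection of any finite matrix over $\E$ has entries in $\E$. Every rational operator over $\Gamma$ is a quotient of two elements of $\E$. If it is bounded, or just square-summable, then it belongs to $\E$.
\end{thm}

Two earlier results are closest to ours. S. Gou\"ezel and S. Lalley \cite{GL13} and Gou\"ezel \cite{Go14} found the leading singularity of the Green function of a symmetric random walk on a hyperbolic group. Their method uses positivity of the coefficients and concerns the top of the spectrum. Very recently E. Bunina, A. Miasnikov and K. Muliarchyk \cite{BMM26} proved the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups, which determines the possible masses of atoms. They show that the support projection of a matrix over $\E$ is equivalent, in the von Neumann algebra, to some projection over $C^*_r(\Gamma)$.

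We take three tools from \cite{BMM26}: the variational Lemma \ref{lewis}, the separating functions and commutator estimates of Section \ref{cuts}, and Step 1 in the proof of Proposition \ref{regularity}. We need them in a different generality, so we include proofs.

Section \ref{prelim} sets up these tools. Section \ref{divsec} proves a division theorem in $\E$ and applies it to rational operators. In Section \ref{mainsec} we factor $a-z_0$ into finitely many irreducible matrices and use the factorization to renormalize the resolvent so that it stays bounded. We then show that bounded resolvents lie on a finite-dimensional analytic set.

\section{Preliminaries}\label{prelim}

\subsection{Weighted convolution algebras}
Our results are elementary for finite groups, so let $\Gamma$ be infinite. Fix a word length $|g|$, with spheres $S_m$.

We consider matrix-valued functions $T$ on $\Gamma$, possibly with countably many rows or columns. We write $|T(g)|$ for the Hilbert--Schmidt norm, $\|T\|^2=\sum_g|T(g)|^2$, and $T_{[m]}$ for the restriction to $S_m$. Juxtaposition is convolution and a dot is the pointwise product. We put $T^*(g)=T(g^{-1})^*$ and $\tau(T)=\operatorname{Tr}T(e)$, and we identify $x\in\Gamma$ with $\delta_x$. A matrix $T$ acts on rows by $v\mapsto vT$, with kernel $T(x^{-1}y)$.

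We use the Haagerup inequality for hyperbolic groups (\cite{dH88}, see also \cite[Lemma 3.1]{BMM26}):
\begin{equation}\label{haagerup}
\|b_{[m]}v\|,\ \|vb_{[m]}\|\le C(1+m)\|b_{[m]}\|\,\|v\|.
\end{equation}
It extends to matrices by taking pointwise norms. For a weight $\omega$ put $\|v\|_\omega=\|\omega\cdot v\|$. For $t\ge0$ put
$$\omega_t(g)=(1+|g|)^2e^{t|g|},\qquad \|v\|_t=\|v\|_{\omega_t},\qquad \|v\|_t'=\|v\|_{1/\omega_t}.$$
Let $\E_t$ and $\E_t'$ be the corresponding Hilbert spaces. They are in duality through $(uv)(e)$, and $\E=\bigcup_{t>0}\E_t$. The inclusion $\E'_s\subset\E'_t$ is compact for $s<t$. Functions in $\E_0'$ are called \emph{tempered}.

By \eqref{haagerup}, left and right convolution by $b$ have norm at most $C\|b\|_0$. Since $(1+|xy|)^2\le2(1+|x|)^2+2(1+|y|)^2$, it follows that
\begin{equation}\label{algebra}
\|uv\|_\omega\le C\|u\|_\omega\|v\|_\omega\quad\text{for }\omega(g)=(1+|g|)^2e^{s\min(|g|,L)},
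\end{equation}
where $C$ is independent of $s\ge0$ and $L\le\infty$. Thus $\E_t$ is a Banach algebra and $\E'_t$ is a Banach bimodule over it. These bounds hold for absolute values, which justifies the associativity of the products used below.

\subsection{Support projections and a variational lemma}
Let $T$ be a bounded convolution operator with $n<\infty$ columns, and let $P_T$ and $Q_T$ be its left and right support projections. For a square-summable row $v$, the equations $vP_T=0$ and $vT=0$ are equivalent. The range of $Q_T$ is the closed span of the translates of the rows of $T$, and $\|P_T\|^2=\tau(P_T)=\tau(Q_T)\le n$.

\begin{lm}\label{continuity}
If $\|T_k-T\|_{\op}\to0$ and $\tau(P_{T_k})\le\tau(P_T)$, then $\|P_{T_k}-P_T\|\to0$. In particular, $P_{T_k}\to P_T$ strongly.
\end{lm}
\begin{proof}
Write $P_k,P$ for the projections. We have $(1-P_k)T=(1-P_k)(T-T_k)\to0$, and $P$ is the $\ell^2$-limit of $T(T^*T+\delta)^{-1}T^*$ as $\delta\to0$. Hence $\|(1-P_k)P\|\to0$. Now use $\|P_k-P\|^2=\tau(P_k)-\tau(P)+2\|(1-P_k)P\|^2$.
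\end{proof}

The next lemma is the argument of \cite[Section 4]{BMM26}, applied to an arbitrary subspace. It is a relative of Lewis's lemma \cite{Le78}.

\begin{lm}\label{lewis}
Let $t>0$ and let $N\subset\E_t^n$ be a closed subspace. There is a matrix $T$ with countably many rows, all in $N$, such that $\|T\|_t\le1$ and every $u\in N$ has the form $u=vT$ with $\|v\|^2\le n\|u\|_t^2$.
\end{lm}
\begin{proof}
Let $\mathcal K$ be the set of all $T^*T$, where $T$ has rows $T_j\in N$ and $\|T\|_t\le1$. The operators $\Sigma=\sum_jT_j\otimes\overline{T_j}$ on $N$ form the weak$^*$ compact convex set of positive operators of trace at most one, and $T^*T$ is an affine function of $\Sigma$. Truncating $T$ to the ball of radius $R$ changes it by at most $Ce^{-tR}$ in operator norm, and after truncation $T^*T$ depends on finitely many matrix coefficients of $\Sigma$. So $\mathcal K$ is convex and norm compact.

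Let $S_\delta$ maximize $\tau(\log(S+\delta))$ on $\mathcal K$. For $u\in N$ with $\|u\|_t=1$, differentiation towards $u^*u$ gives
$$\|u(S_\delta+\delta)^{-1/2}\|^2\le\tau\big((S_\delta+\delta)^{-1}S_\delta\big)\le n.$$
The same bound holds for $S_\delta+\delta'$ if $\delta'\ge\delta$. Thus a limit point $S=T^*T$ of $S_\delta$, as $\delta\to0$, satisfies $\|u(S+\delta)^{-1/2}\|^2\le n$ for every $\delta>0$. The rows $v_\delta=u(S+\delta)^{-1}T^*$ have $\|v_\delta\|^2\le n$ and $\|v_\delta T-u\|^2\le n\delta$. Take a weak limit.
\end{proof}

\subsection{Cuts and commutators}\label{cuts}
Put $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$. There are $\alpha>0$ and a totally bounded metric $\sigma$ on $\Gamma$ with
$$\tfrac12e^{-\alpha(x|y)}\le\sigma(x,y)\le e^{-\alpha(x|y)}\qquad(x\ne y).$$
This is the usual visual metric; see the proof of \cite[Lemma 3.2]{BMM26}. From now on the letter $t$ denotes a number in $(0,\alpha/2]$.

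If $(x|y)$ is bounded, then $x^{-1}$ lies within bounded distance of any geodesic from $e$ to $x^{-1}y$. Hence two sets $X,Y$ at positive $\sigma$-distance have the following property, for some constant $C$.
\begin{enumerate}
\item[(S)] On $X\times Y$ we have $|x|+|y|\le|x^{-1}y|+C$. A pair $(x,y)\in X\times Y$ is determined, up to $C$ choices, by $x^{-1}y$ together with either $|x|$ or $|y|$.
\end{enumerate}

\begin{dfn}
A \emph{cut} is a $\sigma$-Lipschitz function $f:\Gamma\to[0,1]$. We put
$$E_f=\{x:\sigma(x,\supp f)\ge\tfrac1{16}\},\qquad D_f=\{x:\sigma(x,\supp f)<\tfrac1{32}\}.$$
The commutator $[f,T]$ is the operator $v[f,T]=(v\cdot f)T-(vT)\cdot f$, whose kernel is $(f(x)-f(y))T(x^{-1}y)$.
\end{dfn}

Translates and products of cuts are cuts. Property (S) applies to the pair $E_f,D_f$ and to the pair $\Gamma\setminus D_f,\supp f$.

\begin{lm}\label{partition}
There are a finite set $\mathcal F$ of cuts and elements $f_c,f_c'\in\mathcal F$, $c\in\Gamma$, with the following properties.
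\begin{enumerate}
\item $c^{-1}\in E_{f_c}\cap E_{f'_c}$, and $y\in E_{1-f_c}$ whenever $|cy|=|c|+|y|>0$.
\item The functions $\chi_R(g)=1-\sum_{c\in S_R}f'_c(c^{-1}g)$ have finite support, take values in $[0,1]$, and tend to $1$ pointwise as $R\to\infty$.
\end{enumerate}
\end{lm}
\begin{proof}
Fix a finite $\frac1{16}$-net for $\sigma$. Fix a Lipschitz function $\theta$ with values in $[0,1]$ which is $0$ on $[0,\frac18]$ and $1$ on $[\frac14,\infty)$. Put $f_c=\theta(\sigma(p,\cdot))$, where $p$ is a net point closest to $c^{-1}$. The assertions about $f_c$ follow, since $|cy|=|c|+|y|>0$ implies $\sigma(c^{-1},y)\ge\frac12$.

Let $\psi_c(g)=f_c(c^{-1}g)$. Order each sphere $S_R$, and for $c\in S_R$ put
$$f_c'(c^{-1}g)=\psi_c(g)\prod_{c'\in S_R,\ c'<c}(1-\psi_{c'}(g)).$$
If $\psi_c(g)\neq0$, then $c$ is within bounded distance of a geodesic from $e$ to $g$. So only the $c'$ within bounded distance of $c$ matter in the product, and there are finitely many different $f'_c$. Finally, $\chi_R=\prod_{c\in S_R}(1-\psi_c)$ vanishes for $|g|>R$ and equals $1$ for $|g|<R-C$.
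\end{proof}

The following estimates take the place of finite rank of commutators. Put
$$\langle v\rangle_R=\sum_{l\ge0}e^{-t|l-R|/2}\|v_{[l]}\|.$$

\begin{lm}\label{commutator}
Let $f$ be a cut and $\|v\|'_{t/2}<\infty$. With $C$ depending only on $\Gamma$, $f$ and $t$,
\begin{enumerate}
\item $\|v[f,T]\|_t\le C\|T\|_t\|v\|'_{t/2}$,
\item $\sum_{x\in S_R\setminus D_f}\|(xT)\cdot f\|_t^2\le Ce^{-2tR}\|T\|_t^2$,
\item $\sum_{x\in S_R\cap E_f}\|(xv)[f,T]\|_t^2\le C\|T\|_t^2\langle v\rangle_R^2$.
\end{enumerate}
\end{lm}
\begin{proof}
For $z\in S_m$ we have $|y|=|z^{-1}y|-m+2(z|y)$. As $2t\le\alpha$, this gives
$$|f(z)-f(y)|\,\omega_t(y)\le C(1+m)^2e^{-tm}\omega_t(z^{-1}y).$$
By \eqref{haagerup},
\begin{equation}\label{sphere}
\|v_{[m]}[f,T]\|_t\le C(1+m)^3e^{-tm}\|T\|_t\|v_{[m]}\|,
\end{equation}
and (1) follows by summation. Part (2) follows from (S), because $\omega_t(y)\le Ce^{-tR}\omega_t(x^{-1}y)$ for $x\in S_R\setminus D_f$ and $y\in\supp f$.

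For (3), put $\beta_m=\sum_{|l-R|\le m}\|v_{[l]}\|$, and split $xv$ into its restrictions to the sets $S_m\cap D_f$ and $S_m\setminus D_f$. We regard the square root of the sum in (3) as a Hilbert--Schmidt norm.

By (S), the matrix $v(x^{-1}z)$ on $(S_R\cap E_f)\times(S_m\cap D_f)$ has Hilbert--Schmidt norm at most $C\beta_m$. We combine this with the operator bound \eqref{sphere}. By \eqref{haagerup}, the same matrix on $S_R\times(S_m\setminus D_f)$ has operator norm at most $C(1+m)\beta_m$. We combine this with the Hilbert--Schmidt bound (2), since $z[f,T]=-(zT)\cdot f$ for $z\notin D_f$. The total is at most $C\|T\|_t\sum_m(1+m)^3e^{-tm}\beta_m\le C\|T\|_t\langle v\rangle_R$.
\end{proof}

\section{A division theorem and rational operators}\label{divsec}

In this section we prove the following theorem. Modules are left modules of rows.

\begin{thm}\label{division}
\begin{enumerate}
\item For every finite matrix $A$ over $\E_t$ there are $s,C>0$ such that
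$$\|vP_A\|_s\le C\|vA\|_t$$
for all square-summable rows $v$. In particular, $P_A$ and $Q_A$ have entries in $\E$.
\item The $\E$-module generated by any subset of $\E_t^n$ is finitely generated.
\end{enumerate}
\end{thm}

\begin{dfn}
Let $N\subset\E_t^n$ be a closed subspace invariant under left translations. An \emph{$N$-matrix} is a matrix $T$ with at most countably many rows, all in $N$, and with $\|T\|_t<\infty$. We call $N$ \emph{saturated} if
$$vT\in N\ \Longrightarrow\ (v\cdot f)T\in N$$
for every $N$-matrix $T$, square-summable row $v$ and cut $f$. An $N$-matrix $T$ \emph{divides $N$} if, for some $C_0$, every $u\in N$ has the form $vT$ with $\|v\|\le C_0\|u\|_t$. We then write $Du=vP_T$, which depends only on $u$.
\end{dfn}

\begin{pr}\label{regularity}
If $N$ is saturated and $T$ divides $N$, there are $s,C>0$ such that $\|Du\|_s\le C\|u\|_t$ for all $u\in N$.
\end{pr}
\begin{proof}
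Let $P=P_T$, $u\in N$, $v=Du$ and $f\in\mathcal F$. Put
$$p_x=((xv)\cdot f)P,\qquad q_y=((yP)\cdot(1-f))P.$$
Since $v=vP$ and $P=P^*$, splitting $xv$ by $f$ and $1-f$ gives
\begin{equation}\label{split}
v(x^{-1}y)=p_x(y)+(vq_y^*)(x^{-1}).
\end{equation}
By saturation, $p_x=D(p_xT)$ and, row by row, $q_y=D(q_yT)$. Also $P=DT$. We have $p_xT=(xv)[f,T]+(xu)\cdot f$, and similarly for $q_yT$. So Lemma \ref{commutator}(2),(3) and Young's inequality give
\begin{equation}\label{data}
\begin{split}
\sum_{x\in E_f}\omega(x)^2\|p_xT\|_t^2&\le C(\|v\|_\omega^2+\|u\|_t^2),\\
\sum_{y\in E_{1-f}}\omega(y)^2\|q_yT\|_t^2&\le C(\|P\|_\omega^2+1).
\end{split}
\end{equation}
This holds uniformly for $\omega=(1+|g|)^p$ with $0\le p\le3$, and for the weights in \eqref{algebra} with $s\le t/8$.

By Lemma \ref{partition}(1), each $g\ne e$ can be written as $x^{-1}y$ with $|x|=k$, $|y|=|g|-k$ and $(x,y)\in E_f\times E_{1-f}$ for some $f\in\mathcal F$. This is possible for every $k=0,\dots,|g|$.

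\emph{Step 1: polynomial decay of $P$.} Apply \eqref{split} to all rows of $P$. The last term becomes $q_y(x)^*$. For $\omega=(1+|g|)^p$, the bounds \eqref{data} and $\|Du\|\le C_0\|u\|_t$ give
$$\sum_{x\in E_f,\ y\in E_{1-f}}\min\{\omega(x),\omega(y)\}^2|P(x^{-1}y)|^2\le C(\|P\|_\omega^2+1).$$
Summing over $f$ and counting the factorizations of $g$, we obtain
$$\sum_g(1+|g|)^{2p+1}|P(g)|^2\le C(\|P\|_\omega^2+1).$$
Start from $\|P\|^2\le n$ and use this six times. It bounds $\sum_g(1+|g|)^6|P(g)|^2$ in terms of $\Gamma$, $t$, $n$, $C_0$ and $\|T\|_t$.

\emph{Step 2: $\|Du\|_0\le C\|u\|_t$.} Let $P'$ be the left support of $T'=\binom Tu$. This matrix also divides $N$, so Step 1 applies to $P'$, uniformly for $\|u\|_t\le1$. We have $Q_{T'}=Q_T$. By Lemma \ref{continuity} and interpolation, $\|P'-P\oplus0\|_0\to0$ as $\|u\|_t\to0$. From $(v,-1)P'=0$ we get
$$v\big(1-(P-P'_{11})\big)=P'_{21}.$$
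For small $\|u\|_t$, a Neumann series and \eqref{algebra} give $\|v\|_0\le C$. The claim follows by linearity.

\emph{Step 3: exponential decay.} We use a differential inequality in the exponent, a device familiar from \cite{FT89}. Take $\omega$ as in \eqref{algebra} with $L<\infty$, and put
$$Y(s)=1+\sup\{\|Du\|_\omega^2: u\in N,\ \|u\|_t\le1\}.$$
This function is finite, continuous and nondecreasing, and $Y(0)$ does not depend on $L$. Moreover $\|P\|_\omega^2\le CY$. For $\|u\|_t\le1$, \eqref{data} and \eqref{algebra} give
$$\sum_{x\in E_f}\omega(x)^2\|p_x\|_\omega^2\le CY^2,\qquad \sum_{y\in E_{1-f}}\omega(y)^2\|vq_y^*\|_\omega^2\le CY^3.$$
Since $\omega(x^{-1}y)\le\omega(x)\omega(y)$, counting factorizations in \eqref{split} yields
$$\frac{d}{ds}\|v\|_\omega^2\le2\sum_g|g|\,\omega(g)^2|v(g)|^2\le CY(s)^3.$$
Thus $Y(s)\le Y(0)+CsY(s)^3$. By continuity, $Y(s)\le2Y(0)$ on an interval which does not depend on $L$. Let $L\to\infty$.
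\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
Let $N_0\subset\E_t^n$ be a nonempty set. Let $N_{j+1}$ consist of the elements of $\E_t^n$ of the form $vA$, where $v$ is square-summable and $A$ is a finite matrix with rows in $N_j$. These sets increase, and for $j\ge1$ they are translation invariant subspaces. Let $N$ be the closure of their union.

We claim that $N$ is saturated. First let $T$ be an $N$-matrix and let $\xi T=0$ with $\xi$ square-summable. By adding rows to $T$ and extending $\xi$ by zero, we may assume that the rows span a dense subspace of $N$. Approximate $T$ in $\|\cdot\|_t$ by matrices $T_k$ with finitely many nonzero rows, all in $\bigcup_jN_j$. Then $Q_{T_k}\le Q_T$, so $\xi_k=\xi(1-P_{T_k})\to\xi$ by Lemma \ref{continuity}. By Lemma \ref{commutator}(1), the rows
$$(\xi_k\cdot f)T_k=\xi_k[f,T_k]$$
belong to $\bigcup_jN_j$ and converge in $\E_t^n$ to $(\xi\cdot f)T$. So this row lies in $N$. If now $vT=u\in N$, apply this to $\binom Tu$ and $\xi=(v,-1)$. We get $(v\cdot f)T-f(e)u\in N$, which proves the claim.

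By Lemma \ref{lewis} some $T$ divides $N$. Choose $T'$ close to $T$ with finitely many nonzero rows, all in some $N_j$. By Proposition \ref{regularity}, $T-T'=dT$ with $\|d\|_{\op}\le C\|T-T'\|_t<1$. So $T=(1-d)^{-1}T'$, and $T'$ divides $N$.

Suppose that $j\ge1$. Write $T'=HA$ with $\|H\|<\infty$, where $A$ is a finite matrix with rows in $N_{j-1}$. Proposition \ref{regularity} for $T'$ writes each $u\in N$ as $vT'=(vH)A$, with
$$\|vH\|\le C\|v\|_0\|H\|\le C\|u\|_t.$$
Thus $A$ divides $N$. By descent on $j$, some finite matrix $A$ with rows in $N_0$ divides $N$. Proposition \ref{regularity} shows that $N\subset\E^mA$, which proves (2).

For (1), let $N_0$ be the set of rows of the given matrix $A$. Then $A$ divides $N$. If $\|vA\|_t<\infty$, then $vA\in N_1$ and $D(vA)=vP_A$, so Proposition \ref{regularity} gives the inequality. Taking the standard basis rows for $v$ shows that $P_A$ has entries in $\E$. Finally, $Q_A=P_{A^*}$.
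\end{proof}

Let $\mathcal U(\Gamma)$ be the algebra of operators affiliated with the group von Neumann algebra. We call $u\in\mathcal U(\Gamma)$ \emph{rational} if it is an entry of $A^{-1}$, for a square matrix $A$ over $\C\Gamma$ which is invertible over $\mathcal U(\Gamma)$. This includes the division closure of $\C\Gamma$.

\begin{cor}\label{rational}
Every rational operator $u$ has the form $b_1b_2^{-1}$ with $b_1,b_2\in\E$. If $u\in\ell^2(\Gamma)$, then $u\in\E$.
\end{cor}
\begin{proof}
Write $u=cA^{-1}b$ with a scalar row $c$ and a scalar column $b$. Let $K=\binom{K_1}{K_2}$ be the projection $1-Q_{(A,-b)}$, where $K_2$ is the last row. Its entries lie in $\E$, and $AK_1=bK_2$. Hence $uK_2=cK_1$. The column $k=\binom{A^{-1}b}{1}$ satisfies $Kk=k$, so $K_2k=1$ and $P_{K_2}=1$. Therefore $u=cK_1K_2^*(K_2K_2^*)^{-1}$. If $u\in\ell^2(\Gamma)$, Theorem \ref{division}(1) for $K_2$ gives $u\in\E$.
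\end{proof}

\section{Main results}\label{mainsec}

We now turn to the resolvent.

\begin{thm}\label{main}
Let $a=a^*\in M_n(\E)$, $z_0\in\R$ and $\varepsilon>0$. There are an integer $q\ge1$ and a Laurent series $F(w)=\sum_{j\ge-q}F_jw^j$, convergent in $M_n(\E'_\varepsilon)$ for small $w\neq0$, such that
$$(a-z)^{-1}=F\big((z-z_0)^{1/q}\big)$$
for all $z$ near $z_0$ with $\Ima z>0$.
\end{thm}

All matrices in this section are finite.

\subsection{Factorization}
An $m\times n$ matrix $B$ over $\E$ defines an injective map $\E^mP_B\to\E^nQ_B$ between projective modules. Put
$$M(B)=\E^nQ_B/\E^mB,\qquad X(B)=\{\xi\in(\E_0')^m:\ \xi P_B=\xi,\ \xi B=0\}.$$
The module $M(B)$ vanishes exactly when this map is invertible. Hence $M(B)=0$ if and only if $M(B^*)=0$.

Let $\xi\in X(B)$ and let $f$ be a cut. By Lemma \ref{commutator}(1), the row $(\xi\cdot f)B=\xi[f,B]$ lies in $\E^nQ_B$. We call it a \emph{flux} of $\xi$.

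\begin{lm}\label{solutions}
If $M(B)\ne0$, then $X(B)\ne0$. If $M(B)$ is simple, its endomorphisms are scalars.
\end{lm}
\begin{proof}
Suppose that $B$ is bounded below on the range of $P_B$. Then the rows of $Q_B$ have the form $vB$ with $v$ square-summable, and $M(B)=0$ by Theorem \ref{division}(1). So if $M(B)\ne0$, there are unit vectors $v_k=v_kP_B$ with $v_kB\to0$. By duality, $\|v^*w\|'_0\le C\|v\|\|w\|$. Thus $v_k^*v_k$ has a tempered weak limit point $\phi$. Its rows lie in $X(B)$, and $\tau(\phi)=1$.

An endomorphism of $M(B)$ lifts to a pair of matrices with $XB=BY$. The matrix $X$ is determined up to a term $BH$, so $\xi\mapsto\xi X$ is a well-defined bounded operator on the Hilbert space $X(B)$. This is a unital representation of the endomorphism algebra. As spectra are nonempty, for each endomorphism $\varphi$ some $\varphi-\lambda$ is not invertible. If $M(B)$ is simple, then $\varphi=\lambda$.
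\end{proof}

The next lemma plays the role of Rellich's uniqueness theorem.

\begin{lm}\label{flux}
If $\xi\in X(B)$ and all fluxes of $\xi$ lie in $\E^mB$, then $\xi=0$.
\end{lm}
\begin{proof}
The hypothesis passes to linear combinations of translates of $\xi$, so it suffices to prove $\xi(e)=0$. Let $P=P_B$, let $B$ have entries in $\E_t$, and take $s$ from Theorem \ref{division}(1). Choose $\gamma>0$ such that balls of radius $r$ have at most $Ce^{\gamma r}$ elements, and fix
$$0<\varepsilon<\min\{s,\ t/8,\ st/(32\gamma)\}.$$
Theorem \ref{division}(1), with $\varepsilon$ in place of $t$, gives $|(vP)(e)|\le C\|vB\|_\varepsilon$ for finitely supported $v$. By the Hahn--Banach theorem there is a matrix $F$ over $\E'_\varepsilon$ with $BF=P$.

Fix $f\in\mathcal F$ and put $X=E_f\cap S_R$. Consider the finite matrix
$$Z_f(x,y)=\big(((x\xi)[f,B])F\big)(y),\qquad x,y\in X.$$
We shall show that its trace norm tends to zero as $R\to\infty$.

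First let $\beta$ be a scalar function supported on $X$. By hypothesis $(\beta\xi)[f,B]=vB$ with $v=vP$. Theorem \ref{division}(1) and Lemma \ref{commutator}(1) give
$$\|v\|_s\le C\|\beta\xi\|_0'\le C(1+R)^2\|\beta\|.$$
Since $(vB)F=v$, we conclude that
\begin{equation}\label{opnorm}
\|Z_f\|_{\op}\le Ce^{-sR}.
\end{equation}

Next let $\Lambda$ be multiplication by $e^{t|g|/4}$, and put $D=D_f$. As a product of kernels,
$$Z_f=U\Lambda^{-1}K\Lambda^{-1}V,\qquad U=1_X\xi\Lambda^{-1},\quad K=\Lambda^2[f,B]\Lambda^2,\quad V=\Lambda^{-1}F1_X.$$
The bimodule property of $\E'_\varepsilon$ bounds the operator norms of $U$ and $V$ by $Ce^{2\varepsilon R}$. Property (S) gives the same bound for the Hilbert--Schmidt norms of $U1_D$ and $1_DV$. The operator $K$ is bounded by Lemma \ref{commutator}(1), and its block on $D^c\times D^c$ is zero. Its two off-diagonal blocks connect $\supp f$ with $D^c$, so they are Hilbert--Schmidt by (S). Thus each of the three nonzero blocks of $K$ contributes a product with two Hilbert--Schmidt factors.

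Replace the factor $\Lambda^{-1}$ after $U$ by its restriction to $|g|>r$. This changes $Z_f$ by a matrix of rank at most $Ce^{\gamma r}$, and the new product has trace norm at most $Ce^{4\varepsilon R-tr/4}$. Bound the first $Ce^{\gamma r}$ singular values of $Z_f$ by \eqref{opnorm}, and the others by those of the new product. We get
$$\|Z_f\|_{\mathrm{tr}}\le Ce^{\gamma r-sR}+Ce^{4\varepsilon R-tr/4}.$$
For $r=sR/(2\gamma)$ this tends to zero.

Finally, Lemma \ref{partition} gives
$$\sum_{c\in S_R}Z_{f'_c}(c^{-1},c^{-1})=-\big(((\xi\cdot\chi_R)B)F\big)(e)=-\big((\xi\cdot\chi_R)P\big)(e).$$
The left side is at most $C\sum_{f\in\mathcal F}\|Z_f\|_{\mathrm{tr}}$ in norm, so it tends to zero. The right side tends to $-(\xi P)(e)=-\xi(e)$.
\end{proof}

\begin{pr}\label{factorization}
The module $M(B)$ is Noetherian. If it is nonzero, then $B=B_1\cdots B_l$, where each $M(B_i)$ is simple, $P_{B_1}=P_B$, $Q_{B_i}=P_{B_{i+1}}$ and $Q_{B_l}=Q_B$.
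\end{pr}
\begin{proof}
We begin with an observation. Suppose that $\E^mB\subset\E^kT\subset\E^nQ_B$, and write $B=B'T$ with $B'=B'P_T$. Then $Q_T=Q_B$ and $P_{B'}=P_B$. Comparing traces gives $Q_{B'}=P_T$. Hence $M(B')\cong\E^kT/\E^mB$.

Let $B$ have entries in $\E_t$. We claim that any such module $N=\E^kT$ is generated by $N\cap\E_t^n$. By Theorem \ref{division}(2), the module generated by this intersection is generated by the rows of a matrix $S$ over $\E_t$, and it contains the rows of $B$. Write $S=B'T$ as in the observation, and let $\xi\in X(B')$. Then $\xi S=0$, so
$$((\xi\cdot f)B')T=\xi[f,S]\in N\cap\E_t^n.$$
This row equals $wS=wB'T$ for some row $w$ over $\E$. Hence $(\xi\cdot f)B'=wB'$. By Lemma \ref{flux}, $X(B')=0$, and by Lemma \ref{solutions}, $M(B')=0$. This proves the claim.

Every module between $\E^mB$ and $\E^nQ_B$ is a union of such modules $N$. So it is generated by a subset of $\E_t^n$, and it is finitely generated by Theorem \ref{division}(2). Thus $M(B)$ is Noetherian.

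If $M(B)\ne0$, a maximal submodule gives $B=B^{(1)}T_1$ with $M(T_1)$ simple. Continue with $B^{(j-1)}=B^{(j)}T_j$ as long as $M(B^{(j-1)})\ne0$. The rows of the adjoints of the $B^{(j)}$ generate an increasing chain of submodules of $M(B^*)$, with successive quotients $M(T_j^*)\neq0$. So the process stops. The last $B^{(j)}$ is invertible between its supports and can be absorbed into $T_j$.
\end{proof}

\subsection{Renormalization of the inverse}
The argument of this subsection is modelled on semistable reduction \cite{La75} and on the minimization of norms along orbits \cite{KN79}.

Let $J_0$ be a projection over $\E$. Let $J_1,\dots,J_r$ be matrices over $\E$ whose modules $M(J_i)$ are simple and pairwise nonisomorphic. Let $V=\bigoplus_{i=0}^rV_i$ be a finite-dimensional graded Hilbert space, and put
$$J=\bigoplus_i1_{V_i}\otimes J_i,\qquad H=\prod_iGL(V_i).$$
The group $H$ acts by scalar block matrices and commutes with $J$. Perturbations of $J$ will be maps with the same source and target as $J$, and inverses are taken in this sense.

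In the space of maps from the source of $J_i$ to the target of $J_j$, choose a linear complement $\mathcal V_{ij}$ of the subspace $\{XJ_j+J_iY\}$. Elements of
$$\mathcal V=\bigoplus_{i,j}\Hom(V_i,V_j)\otimes\mathcal V_{ij}$$
will be called \emph{reduced}. Using bases of the $\mathcal V_{ij}$, write a reduced element as $\Delta=\sum_\nu\Delta^\nu\otimes e_\nu$, with scalar matrices $\Delta^\nu$.

A graded subspace $W\subset V$ is \emph{invariant} if $W\Delta^\nu\subset W$ for all $\nu$. We write $\pi_W$ for the orthogonal projection onto it. We call $\Delta$ \emph{nilpotent} if all long enough products of the $\Delta^\nu$ vanish. In that case every invariant subspace, and the quotient by it, has a homogeneous basis in which $\Delta$ is strictly triangular.

\begin{lm}\label{triangular}
Let $\Delta$ be reduced and nilpotent, and let $A=J+\Delta$. Let $\mathcal X$ be a set of tempered rows with $\xi P_J=\xi$ and $\xi A=0$. Let $\mathcal Y$ be a set of tempered columns with $Q_J\eta=\eta$ and $A\eta=0$. Suppose that
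$$(\xi[f,A])\eta=0\qquad\text{for all }\xi\in\mathcal X,\ \eta\in\mathcal Y\text{ and all cuts }f.$$
Then there is an invariant subspace $W$ with $\xi\pi_W=\xi$ on $\mathcal X$ and $\pi_W\eta=0$ on $\mathcal Y$.
\end{lm}
\begin{proof}
Let $W$ be the smallest invariant subspace with $\xi\pi_W=\xi$ on $\mathcal X$, and let $A_W=\pi_WA$. Choose a homogeneous basis of $W$ in which $\Delta_{kl}=0$ unless $l<k$, and let $i(k)$ be the degree of the $k$th vector. Then $A_W$ is triangular with injective diagonal blocks. Its cokernel $M$ therefore has a filtration with quotients $M(J_{i(k)})$.

We claim that the fluxes of the elements of $\mathcal X$ generate $M$. Otherwise they are annihilated by a nonzero homomorphism $M\to M(J_j)$, for some $j\ge1$. It lifts to a column of matrices $Y_k$ satisfying
$$J_{i(k)}Y_k+\sum_{l<k}\Delta_{kl}Y_l=X_kJ_j,$$
and we may change each $Y_k$ by a left multiple of $J_j$.

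Suppose inductively that $Y_l=\lambda_lQ_{J_j}$ for $l<k$, where $\lambda_l\in\C$ vanishes unless $i(l)=j$. Then $\sum_{l<k}\lambda_l\Delta_{kl}$ belongs to $\mathcal V_{i(k)j}$ and equals $X_kJ_j-J_{i(k)}Y_k$, so it is zero. Thus $Y_k$ induces a homomorphism $M(J_{i(k)})\to M(J_j)$. By Lemma \ref{solutions} we can make $Y_k$ of the same scalar form.

So the homomorphism is given by a nonzero scalar column $\lambda$ of degree $j$, with $W\Delta^\nu\lambda=0$ for all $\nu$ and $A_W\lambda=\lambda J_j$. For $\xi\in\mathcal X$ the row $\xi\lambda$ lies in $X(J_j)$, and its fluxes vanish in $M(J_j)$. By Lemma \ref{flux}, $\xi\lambda=0$. The invariant subspace $\{w\in W:w\lambda=0\}$ now contradicts the minimality of $W$, and the claim follows.

Hence every row of $\pi_WQ_J$ is an $\E$-linear combination of fluxes and of rows of $A_W$. All of these annihilate $\mathcal Y$.
\end{proof}

\begin{pr}\label{reduction}
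Let $\mathcal W$ be a finite-dimensional space of matrices over $\E_t$ which contains $J$ and is invariant under conjugation by $H$. Let $A_k=J+\Delta_k+\Theta_k$ be invertible on $\ell^2$, where $\Delta_k,\Theta_k\in\mathcal W$, the $\Delta_k$ are reduced, and
$$\Delta_k\to0,\qquad \|\Theta_k\|_t\,(1+\|A_k^{-1}\|)^2\to0.$$
After passing to a subsequence, there are $h_k\in H$ such that $h_kA_kh_k^{-1}$ converges and $\|h_kA_k^{-1}h_k^{-1}\|'_0$ is bounded.
\end{pr}
\begin{proof}
Put $\kappa(h)=\|h\|_{\op}\|h^{-1}\|_{\op}$. Among the $h\in H$ with $\|h\Delta_kh^{-1}\|_t\le1$, choose $h_k$ for which
$$\Psi_k(h)=\kappa(h)^{1/2}\big(1+\|hA_k^{-1}h^{-1}\|'_0\big)$$
is at most twice its infimum. Comparison with $h=1$ gives $\kappa(h_k)\le4(1+\|A_k^{-1}\|)^2$ for large $k$. Hence $h_k\Theta_kh_k^{-1}\to0$, and along a subsequence
$$\tilde A_k=h_kA_kh_k^{-1}\to A=J+\Delta$$
with $\Delta$ reduced. Traces of products of the $\Delta_k^\nu$ are invariant under conjugation and tend to zero. So all nonempty products of the $\Delta^\nu$ have trace zero, and $\Delta$ is nilpotent.

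Put $G_k=\tilde A_k^{-1}$ and $\mu_k=\|G_k\|_0'$. We assume $\mu_k\to\infty$ and derive a contradiction. All limits below are taken along a fixed free ultrafilter.

Let $\mathcal X$ be the set of weak limits in $\E'_0$ of the rows $\xi_k=\beta_kG_k/\mu_k$, where $\|\beta_k\|_0$ is bounded. Define $\mathcal Y$ in the same way from the columns $\eta_k=G_k\beta'_k/\mu_k$. The limits satisfy $\xi A=0$ and $A\eta=0$. Moreover,
$$(\xi_k[f,\tilde A_k])\eta_k=\mu_k^{-1}\Big((\xi_k\cdot f)P_J\beta_k'-\big((\beta_kQ_J)\cdot f\big)\eta_k\Big)\to0\quad\text{in }\E'_0.$$
By Lemma \ref{commutator}(1) and the compactness of $\E_0'\subset\E'_{t/2}$, the rows $\xi_k[f,\tilde A_k]$ converge in $\E_t$ to $\xi[f,A]$. So $(\xi[f,A])\eta=0$, and Lemma \ref{triangular} provides a projection $\pi=\pi_W$.

By duality, the $\E_0'$-norm of a column of $G_k(1-\pi)$ is attained by multiplying on the left by some $\beta_k$ with $\|\beta_k\|_0=1$ and evaluating at $e$. Thus $\|G_k(1-\pi)\|'_0=o(\mu_k)$. Similarly, $\|\pi G_k\|_0'=o(\mu_k)$. Together with the invariance of $W$, this gives
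$$G_k=(1-\pi)G_k\pi+o(\mu_k),\qquad \pi\Delta(1-\pi)=0.$$

Since $\Delta$ is nilpotent, some $h_0\in H$ commuting with $\pi$ conjugates the block diagonal part of $\Delta$ to an element of norm less than $\frac12$. Put $h=h_0(\pi+\lambda(1-\pi))$, with $\lambda>0$ small and fixed. Conjugation by the second factor multiplies the blocks $(1-\pi)\Delta\pi$ and $(1-\pi)G_k\pi$ by $\lambda$. So $\|h\Delta h^{-1}\|_t<1$, and $hh_k$ satisfies the constraint for almost all $k$. But
$$\lim_k\frac{\Psi_k(hh_k)}{\Psi_k(h_k)}\le\kappa(h_0)^{3/2}\lambda^{1/2}<\frac12,$$
which contradicts the choice of $h_k$.
\end{proof}

\subsection{An analytic set of inverses}
On a tree, the Green function satisfies finitely many quadratic equations. The next proposition replaces this fact.

\begin{pr}\label{analytic}
Let $\mathcal W\subset M_d(\E_t)$ be finite-dimensional and let $0<\varepsilon<t/3$. There is a closed set $\mathcal Z\subset\mathcal W\times M_d(\E'_\varepsilon)$ with the following properties.
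\begin{enumerate}
\item If $A\in\mathcal W$ is invertible on $\ell^2$, then near $(A,A^{-1})$ the set $\mathcal Z$ is the graph of inversion.
\item Near any point $(A,G)\in\mathcal Z$ with $G$ tempered, $\mathcal Z$ is an analytic subset of a finite-dimensional complex submanifold.
\end{enumerate}
\end{pr}
\begin{proof}
For $c\in\Gamma$ put $U_c=(c^{-1}G)[f_c,A]$. Given $R\ge1$ and $|g|>R$, choose $c=c(g)\in S_R$ on a geodesic from $e$ to $g$. Define a linear operator $K_R=K_R(A,G)$ by
$$(K_RX)(g)=(U_cX)(c^{-1}g)\quad(|g|>R),\qquad (K_RX)(g)=0\quad(|g|\le R).$$
It is bilinear in $(A,G)$. Lemma \ref{commutator}(3) gives $\sum_{c\in S_R}\|U_c\|_t^2\le C\|A\|_t^2\langle G\rangle_R^2$. Since $|g|=R+|c^{-1}g|$, we obtain
\begin{equation}\label{contraction}
\begin{split}
\|K_RX\|&\le C\|A\|_t\langle G\rangle_R\|X\|,\\
\|K_RX\|'_\varepsilon&\le Ce^{-\varepsilon R}\|A\|_t\langle G\rangle_R\|X\|'_\varepsilon,
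\end{split}
\end{equation}
with $C$ independent of $R$. Note also that $\langle G\rangle_R\le C_R\|G\|'_{t/3}$. Let $\mathcal Z$ be defined by $GA=1$ and the continuous polynomial equations
\begin{equation}\label{riccati}
G-G\cdot1_{\{|g|\le R\}}-K_R(A,G)G=0\qquad(R\ge1).
\end{equation}

(1) If $G=A^{-1}$, then $U_c=((c^{-1}G)\cdot f_c)A$, because $f_c(c^{-1})=0$. Hence $U_cG=(c^{-1}G)\cdot f_c$. As $f_c(c^{-1}g)=1$ for $c=c(g)$, the equations \eqref{riccati} hold.

Conversely, $\langle A^{-1}\rangle_R\to0$ as $R\to\infty$. Fix $R$ so large that both constants in \eqref{contraction} are less than $\frac12$ on a neighbourhood of $(A,A^{-1})$. For a point $(A_1,G_1)\in\mathcal Z$ in this neighbourhood, \eqref{riccati} gives
$$G_1=\sum_{j\ge0}K_R(A_1,G_1)^j\big(G_1\cdot1_{\{|g|\le R\}}\big),$$
and this series converges in $\ell^2$. Since $G_1A_1=1$ and $A_1$ is invertible, $G_1=A_1^{-1}$.

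(2) If $G$ is tempered, then $\langle G\rangle_R\le C(1+R)^2$. Fix $R$ so large that $K_R(A,G)$ has norm less than one on $M_d(\E'_\varepsilon)$. The derivative of \eqref{riccati} with respect to $G$ is
$$X\mapsto X-K_R(A,G)X-X\cdot1_{\{|g|\le R\}}-K_R(A,X)G.$$
The last two terms are bounded by a multiple of $\|X\|'_{t/3}$, so they are compact. Thus the derivative is Fredholm. Compose this one equation with a projection onto the range of the derivative. By the implicit function theorem, the solutions of the resulting equation form a finite-dimensional complex submanifold near $(A,G)$. Inside it, $\mathcal Z$ is the common zero set of a family of holomorphic functions, hence an analytic subset.
\end{proof}

We also use the following local form of Hironaka's resolution of singularities (see \cite{BM97}). Let $\phi$ be a holomorphic function on a complex analytic set $Y$. After shrinking $Y$ around a given point, there is a proper surjective holomorphic map from a complex manifold onto $Y$, such that the pullback of $\phi$ is locally either zero or a unit times a monomial.

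\begin{proof}[Proof of Theorem \ref{main}]
The projection $p$ onto the kernel of $a-z_0$ lies in $M_n(\E)$, by Theorem \ref{division}. The resolvents of $a$ and $a+p$ differ by $p$ times a rational function of $z$. So we may assume that $a-z_0$ is injective. We may also assume that it is not invertible. Proposition \ref{factorization} then gives $a-z_0=B_1\cdots B_m$, with each $M(B_i)$ simple.

\emph{Step 1: a normal form.} On the direct sum of the sources of the $B_i$, define
$$(v_0,\dots,v_{m-1})\mathbf B(\zeta)=(v_{i-1}B_i-\zeta v_i)_{i=1}^m,\qquad v_m=v_0.$$
Put $z=z_0+\zeta^m$. For $\zeta\neq0$, the equation $v\mathbf B(\zeta)=u$ is equivalent to
$$v_0(a-z)=\sum_{i=1}^m\zeta^{i-1}u_iB_{i+1}\cdots B_m,\qquad v_i=\zeta^{-1}(v_{i-1}B_i-u_i)\quad(0<i<m).$$
So for nonreal $z$ the map $\mathbf B(\zeta)$ is invertible, and one block of its inverse is $\zeta^{m-1}(a-z)^{-1}$. Choose $\zeta_k$ with $\zeta_k^m=\sqrt{-1}/k$. Then $\|\mathbf B(\zeta_k)^{-1}\|_{\op}\le C|\zeta_k|^{-2m}$.

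We have $\mathbf B(0)=\bigoplus_i B_i$. By Schanuel's lemma, two injective maps of projective modules with isomorphic cokernels become equivalent after adding identity blocks. Hence, after adding an identity block to $\mathbf B(\zeta)$ and composing with constant isomorphisms, its value at $0$ is a matrix $J$ as in the previous subsection. The source and target are isomorphic, and by enlarging $J_0$ we make them free.

Multiplication by $1+\zeta^jX$ on the left and by $1+\zeta^jY$ on the right changes the coefficient of $\zeta^j$ by $XJ+JY$, and leaves lower coefficients unchanged. Doing this for $j=1,\dots,4m$, we reach a polynomial
$$A(\zeta)=J+\Delta(\zeta)+O(\zeta^{4m+1}),$$
where $\Delta(\zeta)$ is reduced and $\Delta(0)=0$. We still have $\|A(\zeta_k)^{-1}\|\le C|\zeta_k|^{-2m}$. There are polynomials $L(\zeta),R(\zeta)$ with matrix coefficients over $\E$ such that
\begin{equation}\label{recover}
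\zeta^{m-1}(a-z)^{-1}=R(\zeta)A(\zeta)^{-1}L(\zeta)
\end{equation}
for small $\zeta$ with $z$ nonreal.

\emph{Step 2: a convergent sequence on an analytic set.} Let $\mathcal H=\bigoplus_i\End(V_i)$. Let $\mathcal W$ be the span of all $b_1A(\zeta)b_2$ with $b_1,b_2\in\mathcal H$ and $\zeta\in\C$. This space is finite-dimensional. Choose bases in the source and target of $J$. Take $t$ so small that $\mathcal W$, the coefficients of $L$ and $R$, and the changes of basis and their inverses all have entries in $\E_t$. It is enough to treat $\varepsilon<t/3$.

By Proposition \ref{reduction}, along a subsequence $\tilde A_k=h_kA(\zeta_k)h_k^{-1}$ converges and $G_k=\tilde A_k^{-1}$ is bounded in $\E'_0$. We may assume that $G_k$ converges in $\E'_\varepsilon$ to a tempered limit. The changes of basis preserve these properties, so Proposition \ref{analytic} applies to $\mathcal W$.

Let $Y$ be the set of all
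$$(\zeta,\theta,b_1,b_2,A,G)\in\C^2\times\mathcal H^2\times\mathcal Z\quad\text{with}\quad b_1b_2=\theta^2,\quad\theta^2A=b_1A(\zeta)b_2.$$
Put $\theta_k=(\|h_k\|_{\op}+\|h_k^{-1}\|_{\op})^{-1}$. The points
$$y_k=(\zeta_k,\theta_k,\theta_kh_k,\theta_kh_k^{-1},\tilde A_k,G_k)$$
lie in $Y$, and we may assume that they converge. Near the limit, $Y$ is a finite-dimensional analytic set by Proposition \ref{analytic}(2). The function
$$\Phi=R(\zeta)b_2Gb_1L(\zeta)$$
is holomorphic on it, with values in $M_n(\E'_\varepsilon)$. By Proposition \ref{analytic}(1) and \eqref{recover},
\begin{equation}\label{physical}
\Phi=\theta^2\zeta^{m-1}(a-z_0-\zeta^m)^{-1}\quad\text{on a neighbourhood of each }y_k\text{ in }Y.
\end{equation}

\emph{Step 3: the expansion.} Apply resolution of singularities to the function $\theta\zeta$ on $Y$. By properness, a subsequence of lifts of the $y_k$ converges. Take a coordinate polydisc $u=(u_1,\dots,u_d)$ centred at the limit. There $\theta\zeta$ is not identically zero, so each of $\theta$ and $\zeta$ is a unit times a monomial. Since $\zeta$ vanishes at the centre, we can absorb its unit into a coordinate. Thus $\zeta=u^{l\nu}$, where $l\ge1$ and $\nu$ is a primitive nonzero multi-index.

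The function $F=\Phi/(\theta^2\zeta^{m-1})$ is a Laurent series in $u$ whose exponents are bounded below. By \eqref{physical}, it is a holomorphic function of $\zeta$ on a nonempty open set. So the identities
$$\Big(\nu_ju_i\frac{\partial}{\partial u_i}-\nu_iu_j\frac{\partial}{\partial u_j}\Big)F=0$$
hold there, and hence everywhere. Only exponents in $\Z\nu$ can therefore occur. In other words, $F$ is a convergent Laurent series in $w=u^\nu$, with a finite principal part.

Put $q=lm$. By \eqref{physical}, $F(w)=(a-z_0-w^q)^{-1}$ on an open subset of a sector on which $\Ima w^q>0$. By the identity theorem this holds on the whole sector, near $0$. After multiplying $w$ by a $q$th root of unity, the sector is the image of the principal branch of $(z-z_0)^{1/q}$. Finally, $\|(a-z)^{-1}\|_{\op}\le1/\Ima z$ shows that no exponent is smaller than $-q$.
\end{proof}

\begin{cor}\label{spectral}
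Let $a=a^*\in M_n(\E)$, and let $\mu$ be its spectral distribution with respect to $\tau$. There is a finite set $S\subset\R$ such that $\mu$ has a real analytic density on $\R\setminus S$. On each side of each $z_0\in S$, the density is a convergent Laurent series in $|x-z_0|^{1/q}$ with finite principal part, for some $q$. The spectrum of $a$ is a finite union of intervals and points.
\end{cor}
\begin{proof}
Let $z_0\in\R$. By Theorem \ref{main}, $\tau((a-z)^{-1})$ continues analytically from the upper half-plane across an interval on each side of $z_0$. By Stieltjes inversion, $\mu$ has on these intervals the density $\pi^{-1}\Ima\tau\big(F((x-z_0)^{1/q})\big)$, which is of the stated form. Cover the spectrum by finitely many such neighbourhoods, and let $S$ be the set of their centres.

On each component of $\R\setminus S$ the density vanishes identically or has isolated zeros. This proves the last assertion, because $\tau$ is faithful.
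\end{proof}

\begin{rem}
Let $B$ be a matrix over $\C\Gamma$ and take $a=B^*B$. By Corollary \ref{spectral}, either $\mu((0,\lambda^2])=0$ for small $\lambda>0$, or $\mu((0,\lambda^2])\sim c\lambda^r$ with $c>0$ and a positive rational number $r$. This is the assertion about Novikov--Shubin invariants made in the introduction. It also shows that $B$ is of determinant class.

Spectral distributions do not change when we pass to a larger group. So these conclusions, and Corollary \ref{spectral}, hold for matrices over the group algebra of any subgroup of a hyperbolic group. By Corollary \ref{rational}, Theorem \ref{main} also applies to all bounded self-adjoint rational operators.
\end{rem}

\begin{rem}
Both theorems fail for $\Z^2$. The Green function of the square lattice has logarithmic singularities, and $|1-z|^2/(|1-z|^2+|1-w|^2)$ is a bounded rational function on the torus which is not continuous.

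Theorem \ref{main} is a local statement. We do not claim that the resolvent is a globally algebraic function, as it is for free groups, and our proof gives no bound on $q$.
\end{rem}

\end{document}
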